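\documentclass[reqno,11pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\bj}{\mathbf j}
\newcommand{\bs}{\mathbf s}
\newcommand{\bn}{\mathbf n}
\newcommand{\dwn}{\triangledown}
\newcommand{\lef}{\triangleleft}
\newcommand{\de}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
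\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Optimal discrepancy for almost every cut and project set\\
\large An approach via Hecke neighbours and Kakeya estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the growth exponent of the discrepancy, maximised over all translations, of a cut and project set built from almost every lattice. Let $d_\dwn$ and $d_\lef$ be the physical and internal dimensions. For any window with Lipschitz boundary, the discrepancy in cubes of size $t$ is $O(t^{\frac{d_\dwn}{2}(1-\frac1{d_\lef})+\eps})$, and the same holds in balls if $d_\lef>d_\dwn$. If $d_\lef\le d_\dwn$, the discrepancy in balls is $O(t^{\frac{d_\dwn-1}{2}+\eps})$ outside a set of radii of density zero. For smooth positively curved windows these exponents are exact. The proof combines the finite field Kakeya maximal theorem with a new inequality of Rosenthal type for sums over a random lattice.
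\end{abstract}

\section{Introduction}

\subsection{Cut and project sets}

Cut and project sets are the standard mathematical model of a quasicrystal. Write
\[
\R^d\cong\E=\E_\dwn\oplus\E_\lef\cong\R^{d_\dwn}\oplus\R^{d_\lef},\qquad d_\dwn,d_\lef\ge1,
\]
with projections $\pi_\dwn,\pi_\lef$. A lattice $\Gamma\subset\E$, a translation $z\in\E$ and a bounded \emph{window} $\Omega_\lef\subset\E_\lef$ determine the set
\[
\Lambda(\Gamma+z,\Omega_\lef):=\pi_\dwn\big((\Gamma+z)\cap\pi_\lef^{-1}(\Omega_\lef)\big).
\]
We only consider lattices on which $\pi_\dwn$ is injective; this excludes a null set. We count the points of $\Lambda$ in dilates of a \emph{search region} $\Omega_\dwn\subset\E_\dwn$, and measure the error by the \emph{uniform discrepancy}
\[
\Delta^*(t):=\sup_{z\in\E}\abs{\#\big(\Lambda(\Gamma+z,\Omega_\lef)\cap t\Omega_\dwn\big)-\frac{\vol(\Omega_\dwn)\vol(\Omega_\lef)}{\covol(\Gamma)}t^{d_\dwn}}.
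\]
The supremum allows the search region and the window to be placed anywhere.

Koivusalo and Lagac\'e \cite{KL} bounded $\Delta^*$ in terms of diophantine properties of $\Gamma$, and in an appendix to their paper Bj\"orklund and Hartnick showed sharpness for lattices of Liouville type. Those lattices form a null set. For a typical lattice, the upper and lower bounds of \cite{KL} are a power of $t$ apart. Our aim is to find the true exponent.

\subsection{Uniform upper bounds for typical lattices}

We need three pieces of terminology.

\begin{defi}
Let $0<s\le1$. A nonempty bounded set $\Omega\subset\R^n$ is \emph{$s$-regular} if the $r$-neighbourhood of $\partial\Omega$ has volume $O(r^s)$ for $0<r\le1$. It is \emph{curved} if it is a convex body with smooth boundary and positive principal curvatures (an interval if $n=1$). A subset of $[1,\infty)$ is \emph{thin} if, for some $c>0$, its intersection with $[1,T]$ has measure $O(T^{1-c})$.
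\end{defi}

Convex bodies, polytopes and bounded Lipschitz domains are $1$-regular. Two exponents will compete, one coming from the boundary of the search region and one from the boundary of the window:
\[
\kappa_\dwn:=\frac{d_\dwn-1}{2},\qquad\kappa_\lef:=\frac{d_\dwn}{2}\Big(1-\frac1{d_\lef}\Big).
\]
We have $\kappa_\lef>\kappa_\dwn$ exactly when $d_\lef>d_\dwn$. Throughout, ``almost every'' refers to Haar measure on the lattices of any fixed covolume.

\begin{theorem}\label{thm:main}
Let $\Omega_\lef$ be $1$-regular. Suppose that either
\begin{enumerate}
\item[(a)] $\Omega_\dwn$ is a parallelepiped, or
\item[(b)] $\Omega_\dwn$ is curved and $d_\lef>d_\dwn$.
\end{enumerate}
Then for almost every $\Gamma$ and every $\eps>0$ there is $C>0$ such that
\[
\Delta^*(t)\le Ct^{\kappa_\lef+\eps}\qquad\text{for all }t\ge1.
\]
\end{theorem}

If a thin set of dilations is discarded, we need no assumption on the dimensions and no curvature.

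\begin{theorem}\label{thm:most}
Let $\Omega_\dwn$ and $\Omega_\lef$ be $1$-regular. For almost every $\Gamma$ and every $\eps>0$,
\[
\Delta^*(t)\le t^{\max\{\kappa_\dwn,\kappa_\lef\}+\eps}\qquad\text{for all $t$ outside a thin set}.
\]
If moreover $\Omega_\dwn$ is curved and $3\le d_\lef\le d_\dwn$, then $\Delta^*(t)=O(t^{\kappa_\dwn+\frac1d+\eps})$ for all $t\ge1$.
\end{theorem}

Both theorems follow from Theorem \ref{thm:general}, which also covers fractal boundaries.

Let us compare them with earlier work. The estimates of \cite[Section 4]{KL} are uniform in $z$ and hold for an explicit class of lattices, but they save less than a factor $t^2$ on the trivial bound $t^{d_\dwn}$. Uniform estimates in cubes were also obtained by Haynes, Kelly and Weiss \cite{HKW}. When the window and the search region are both polytopes, the discrepancy is typically a power of $\log t$; see Skriganov \cite{Sk} and Haynes, Julien, Koivusalo and Walton \cite{HJKW}.

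For general windows, the strongest almost sure bound we know of comes from Schmidt's theorem \cite{Sc60}, which R\"uhr, Smilansky and Weiss \cite{RSW} extended to other invariant measures on cut and project sets. It gives the square root error $O(t^{d_\dwn/2+\eps})$, for a single translation. Our exponents are below this barrier, and they hold for all translations at once. The exponent $\kappa_\dwn$ is the one conjectured by Hardy in the circle problem and by G\"otze \cite{Go} for generic lattices. When $d_\dwn=1$, the exponent $\kappa_\lef$ is the normalisation in the limit theorem of Dolgopyat and Fayad \cite{DF} for random toral translations.

\subsection{Matching lower bounds}

Each of the two exponents is attained as soon as the corresponding boundary is curved.

\begin{theorem}\label{thm:lower}
Let $\Omega_\dwn,\Omega_\lef$ be bounded sets of positive volume, and let $\eps>0$.
\begin{enumerate}
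\item[(a)] If $\Omega_\lef$ is curved, then for almost every $\Gamma$ we have $\Delta^*(t)\ge t^{\kappa_\lef-\eps}$ for all large $t$.
\item[(b)] If $\Omega_\dwn$ is curved, then for almost every $\Gamma$ we have $\Delta^*(t)\ge t^{\kappa_\dwn-\eps}$ outside a thin set.
\item[(c)] If $\Omega_\lef$ is a ball and $d_\lef\not\equiv1\pmod4$, then for every $\Gamma$ there is $c>0$ with $\Delta^*(t)\ge ct^{\kappa_\lef}$ for all $t\ge1$.
\end{enumerate}
\end{theorem}

For balls, a stronger form of (b) is in \cite{KL}, whose method we follow. Part (c) says that no choice of lattice does better than a typical one. Taken together, the three theorems show that if both sets are curved, then for almost every lattice
\[
\frac{\log\Delta^*(t)}{\log t}\longrightarrow\frac{d_\dwn}{2}\Big(1-\frac{1}{\max\{d_\dwn,d_\lef\}}\Big).
\]
The limit holds along a set of $t$ of density one in all dimensions, and along all $t$ if $d_\lef>d_\dwn$.

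We are not able to remove the exceptional radii for balls with $d_\dwn\ge\max\{2,d_\lef\}$; this would be the exact analogue of G\"otze's conjecture. We also point out that our null set of lattices depends on $\Omega_\dwn$ and $\Omega_\lef$ and is not explicit.

\subsection{Alternative interpretation: all translates of a random lattice}

The quantity $\Delta^*(t)$ is the largest error made in counting points of a translate of $\Gamma$ in $t\Omega_\dwn\times\Omega_\lef$. A variance computation predicts our exponents for one translate. The difficulty is to control all of them, and we do this in two steps.

First, we show that for a random lattice and a random translation, moments of the counting error up to order $2\lceil d/2\rceil$ are essentially those of a Gaussian variable, provided that neither the test function nor its Fourier transform has large peaks. This is Theorem \ref{thm:rosenthal}, an analogue of Rosenthal's inequality \cite{Ros}. The moments are given by formulae of Siegel and Rogers \cite{Si,Rog}. Rather than estimate the terms of those formulae one by one, we use the way they depend on the covolume.

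Second, we view $\Gamma$ as a random superlattice, or Hecke neighbour, of a lattice $\Gamma_1$ of prime index $\ell$. The error for $\Gamma$ is then a sum of errors for $\Gamma_1$ along a line in $(\Z/\ell\Z)^d$, and the supremum over translations becomes a Kakeya maximal function. It is controlled by the theorem of Ellenberg, Oberlin and Tao \cite{EOT}, which builds on Dvir's polynomial method \cite{Dv}.

The idea of pairing Hecke neighbours with finite field Kakeya bounds is due to Ordentlich, Regev and Weiss \cite{ORW1,ORW2}, who studied lattice coverings as $d\to\infty$; see also Lund \cite{Lu}. Using a Kakeya estimate to turn an averaged gain into a uniform one goes back to Bourgain \cite{Bo}.

\subsubsection*{Plan of the paper}

Section \ref{sec:notation} fixes notation and states the results we quote. Section \ref{sec:general} states the general counting theorem and deduces Theorems \ref{thm:main} and \ref{thm:most} from it. The moment inequality is proved in Section \ref{sec:moments} and turned into a bound for all translates in Section \ref{sec:kakeya}. Section \ref{sec:approx} splits indicator functions into band-limited pieces, and Section \ref{sec:upper} proves the general theorem. The lower bounds are in Section \ref{sec:lower}.

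\section{Notation, definitions and quoted results}\label{sec:notation}

\subsection{Asymptotic notation}

We write $f\lesssim g$ or $f=O(g)$ if $\abs f\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Multiplicative constants may depend on the dimensions, on the fixed sets and on $\eps$. A constant $C$ in an exponent never depends on $\eps$. We fix
\[
p=2q:=\text{the even number in }\{d,d+1\}.
\]

\subsection{Random lattices}

We write $\Gamma^\dagger$ for the dual lattice and $\lambda(\Gamma)$ for the length of a shortest nonzero vector. By transference \cite{Ca},
\begin{equation}\label{eq:transfer}
\sup_{z\in\E}\dist(z,\Gamma)\lesssim\lambda(\Gamma^\dagger)^{-1},\qquad\lambda(\Gamma)\gtrsim\covol(\Gamma)\,\lambda(\Gamma^\dagger)^{d-1}.
\end{equation}

It is convenient to randomise the covolume. Fix a smooth $\phi\ge0$ supported in $[1/2,2]$ with $\phi(u)=\phi(1/u)$ and $\int\phi(u)\de u/u=1$. For $\delta>0$, the symbols $\Pb_\delta$ and $\Ex_\delta$ refer to the random lattice $\Gamma$ obtained by drawing $u$ with law $\phi(u)\de u/u$ and then a Haar random lattice of covolume $u\delta$. We omit the index when $\delta=1$. This law is invariant under matrices of determinant $\pm1$, and $\Gamma^\dagger$ has law $\Pb_{1/\delta}$.

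For $1\le j<d$, Siegel's formula \cite{Si,Rog} reads
\begin{equation}\label{eq:siegel}
\Ex_\delta\sum_{\substack{\xi_1,\dots,\xi_j\in\Gamma^\dagger\\ \text{linearly independent}}}G(\xi)=c_j\,\delta^j\int_{\E^j}G,\qquad c_j>0.
\end{equation}
It also holds, with another positive constant, for the sum over \emph{primitive} tuples, that is, those which extend to a basis of $\Gamma^\dagger$. For $j=d$, let $a(N)$ be the number of sublattices of index $N$ in $\Z^d$. It is classical that
\[
\sum_Na(N)N^{-w}=\zeta_d(w):=\zeta(w)\zeta(w-1)\cdots\zeta(w-d+1),\qquad\sum_{N\le X}a(N)\lesssim X^d.
\]
The tuples generating a sublattice of index $N$ unfold to $a(N)$ times Haar measure on the set $\{\abs{\det\xi}=N/(u\delta)\}$. Integrating in $u$ gives
\begin{equation}\label{eq:siegelfull}
\Ex_\delta\sum_{\substack{\xi_1,\dots,\xi_d\in\Gamma^\dagger\\ \text{linearly independent}}}G(\xi)=c_d\int_{\E^d}\frac{G(\xi)}{\abs{\det\xi}^d}\sum_{N\ge1}a(N)\,\phi\Big(\frac{N}{\delta\abs{\det\xi}}\Big)\de\xi.
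\end{equation}
The weight multiplying $G$ is $O(\delta^d)$. Finally, for a measurable $\Upsilon\subset\E\setminus\{0\}$,
\begin{equation}\label{eq:hit}
\Pb(\Gamma^\dagger\cap\Upsilon\neq\varnothing)\lesssim\vol(\Upsilon),\qquad\Pb(\Gamma^\dagger\cap\Upsilon=\varnothing)\lesssim\vol(\Upsilon)^{-1}.
\end{equation}
The first bound follows from \eqref{eq:siegel}, and the second is \cite[Theorem 2.2]{AM}.

\subsection{Fourier transforms}

Let $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\de x$. If $\hat f$ is continuous with compact support, put
\[
S_\Gamma f(z):=\sum_{\xi\in\Gamma^\dagger\setminus\{0\}}\hat f(\xi)e^{2\pi i\xi\cdot z}.
\]
When $f$ is also integrable, Poisson summation gives
\begin{equation}\label{eq:poisson}
S_\Gamma f(z)=\covol(\Gamma)\sum_{\gamma\in\Gamma}f(\gamma+z)-\int_\E f.
\end{equation}
The symbol $\fint$ denotes the average over $z\in\E/\Gamma$.

Let $\Omega\subset\R^n$ be curved, with indicator $\chi_\Omega$, surface measure $\sigma_\Omega$ and support function $H$. Stationary phase \cite{He} gives
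\begin{equation}\label{eq:decay}
\abs{\hat\sigma_\Omega}+\abs{\nabla\hat\sigma_\Omega}\lesssim(1+\abs\xi)^{-\frac{n-1}2},\qquad\abs{\hat\chi_\Omega}+\abs{\nabla\hat\chi_\Omega}\lesssim(1+\abs\xi)^{-\frac{n+1}2}.
\end{equation}
For unit vectors $v$ and $r\ge1$ it also gives, with $\abs{a_\pm(v)}\asymp1$,
\begin{equation}\label{eq:herz}
\hat\chi_\Omega(rv)=r^{-\frac{n+1}2}\big(a_+(v)e^{-2\pi irH(v)}+a_-(v)e^{2\pi irH(-v)}+O(r^{-1})\big).
\end{equation}

\subsection{Three results from harmonic analysis}

The first is the finite field Kakeya maximal theorem \cite{EOT}. For $\ell$ prime and $G:(\Z/\ell\Z)^d\to\R$,
\begin{equation}\label{eq:EOT}
\operatorname*{avg}_{a\ne0}\ \max_x\Big(\frac1\ell\sum_{j\bmod\ell}\abs{G(x+ja)}\Big)^p\lesssim\operatorname*{avg}_x\abs{G(x)}^p,
\end{equation}
with a constant independent of $\ell$. It is proved in \cite{EOT} with exponent $d$, and the case $p\ge d$ follows by Jensen's inequality.

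The other two are needed only when $d=2q-1$ is odd. Put $n=q-1$. For a $q$-dimensional subspace $\F\subset\E$ and $y\in\F$, let $\CR g(\F,y)=\int_{y+\F^\perp}g$. The $n$-plane inequality of Drury and Christ \cite{Dr,Ch} states that $\CR$ maps $\mathrm L^{(d+1)/(n+1)}$ to $\mathrm L^{d+1}$. In our case this means
\begin{equation}\label{eq:drury}
\int\!\!\int_\F\abs{\CR g(\F,y)}^{p}\de y\de\F\lesssim\norm g_2^{p}.
\end{equation}

For a Schwartz function $\Psi$ on real $n\times n$ matrices, let $\CZ(\Psi,\alpha)=\int\Psi(x)\abs{\det x}^{\alpha-n}\de x$, which converges for $\operatorname{Re}\alpha>n-1$. By Cayley's identity it extends meromorphically, with poles of order at most $n$ at integers only. Away from the poles it is bounded on vertical strips by finitely many Schwartz seminorms of $\Psi$. Writing $\mathsf G$ for Euler's gamma function, it satisfies the functional equation (see \cite{Ru})
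\begin{equation}\label{eq:FE}
\CZ(\Psi,\alpha)=\gamma_n(\alpha)\,\CZ(\hat\Psi,n-\alpha),\qquad\gamma_n(\alpha)=\pi^{\frac{n(n-2\alpha)}2}\prod_{j=0}^{n-1}\frac{\mathsf G(\frac{\alpha-j}2)}{\mathsf G(\frac{n-\alpha-j}2)}.
\end{equation}
On the imaginary axis, $\gamma_n$ is bounded away from a pole of order at most $n$ at $0$.

\section{Lattice point counts and the general theorem}\label{sec:general}

For a bounded measurable $\Omega\subset\E$ put
\[
\Delta^*(\Omega;\Gamma):=\sup_{z\in\E}\abs{\#((\Gamma+z)\cap\Omega)-\frac{\vol(\Omega)}{\covol(\Gamma)}}.
\]
Since $\pi_\dwn$ is injective on $\Gamma$, we have $\Delta^*(t)=\Delta^*(t\Omega_\dwn\times\Omega_\lef;\Gamma)$. We treat products with any number of factors. For $k\ge1$ let
\[
\theta(k):=\frac{k-1}{k+\min\{k,d-1\}},\qquad\text{so that}\qquad\theta(k)=\frac12-\frac1{2k}\quad\text{if }k\le d-1.
\]

\begin{theorem}\label{thm:general}
Let $\E=\R^{n_1}\times\dots\times\R^{n_r}$ have dimension $d\ge2$, and let $\Omega_i\subset\R^{n_i}$ be $s_i$-regular. Put $\Omega(t)=t\Omega_1\times\Omega_2\times\dots\times\Omega_r$. For every $\eps>0$ there is $c>0$ such that the following hold uniformly in $A\in\GL(d,\R)$ with $V:=\abs{\det A}\ge1$.
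\begin{enumerate}
\item[(a)] With $k=\max_in_i/s_i$,
\[
\Pb\big(\Delta^*(A\Omega(1);\Gamma)>V^{\theta(k)+\eps}\big)\lesssim V^{-c}.
\]
\item[(b)] If $d\ge3$ and $\Omega_1$ is curved, then with $k=\max\{\frac{p}{p-2}n_1,\frac{n_2}{s_2},\dots,\frac{n_r}{s_r}\}$,
\[
\Pb\Big(\sup_{1\le t\le2}\Delta^*(A\Omega(t);\Gamma)>V^{\theta(k)+\eps}\Big)\lesssim V^{-c}.
\]
\end{enumerate}
\end{theorem}

We prove these estimates for an explicit majorant of $\Delta^*$ which is Borel in $(A,\Gamma)$, so no question of measurability arises.

Dilating $\E_\dwn$ changes the covolume, preserves Haar measure and only rescales $t$. It is therefore enough to prove the theorems of the introduction $\Pb$-almost surely. It is also enough to treat each small $\eps$ separately.

\begin{proof}[Proof of Theorem \ref{thm:main}]
In case (b), take $\Omega_1=\Omega_\dwn$ and $\Omega_2=\Omega_\lef$, and let $A$ dilate $\E_\dwn$ by $T$, so that $V=T^{d_\dwn}$. As $d\ge2d_\dwn+1$, we have $p\ge2d_\dwn+2$, and so $\frac p{p-2}d_\dwn\le d_\dwn+1\le d_\lef$. Thus $k=d_\lef\le d-1$ and $V^{\theta(k)}=T^{\kappa_\lef}$. The claim follows from Theorem \ref{thm:general}(b) and the Borel--Cantelli lemma, with $T$ running over powers of $2$.

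In case (a), a linear change of variables makes $\Omega_\dwn$ a unit cube. We use Theorem \ref{thm:general}(a) with $d_\dwn$ factors $[0,1)$ and the factor $\Omega_\lef$, so that again $k=d_\lef$. Let $T$ be a power of $2$. Call a box $Q=\prod[0,2^{a_i})$, $a_i\in\Z$, \emph{basic} if its sides lie in $[T^{-d},T]$. There are $O(\log^dT)$ basic boxes. Hence almost surely, for all large $T$, every basic box of volume at least $T^\eps$ satisfies
\[
\Delta^*(Q\times\Omega_\lef;\Gamma)\le\vol(Q)^{\theta(k)+\eps}\le T^{\kappa_\lef+d\eps}.
\]
A smaller basic box is contained in one of volume between $T^\eps$ and $2T^\eps$, so its discrepancy is $O(T^\eps)$. A cube of side $t\le T/2$ lies between two half-open cubes whose sides are multiples of $T^{-d}$ and whose volumes differ by $O(1)$. By binary expansion, each of these is a disjoint union of $O(\log^dT)$ translates of basic boxes.
\end{proof}

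\begin{proof}[Proof of Theorem \ref{thm:most}]
Apply Theorem \ref{thm:general}(a) to $\Omega_\dwn\times\Omega_\lef$, with $A$ dilating $\E_\dwn$ by $t$. Here $k=\max\{d_\dwn,d_\lef\}\le d-1$. By Fubini's theorem, the set of $t\in[T,2T]$ at which the bound fails has expected measure $O(T^{1-c})$. By Markov's inequality and Borel--Cantelli, its measure is almost surely at most $T^{1-c/2}$ for all large dyadic $T$.

If $3\le d_\lef\le d_\dwn$, then $d_\lef\le\frac p{p-2}d_\dwn\le d_\dwn+2\le d-1$. Theorem \ref{thm:general}(b) then gives the exponent $d_\dwn\theta(k)=\kappa_\dwn+1/p\le\kappa_\dwn+1/d$ for all $t$.
\end{proof}

\section{Interlude I: moments of lattice sums}\label{sec:moments}

This section proves the following inequality.

\begin{theorem}\label{thm:rosenthal}
Let $\eps>0$ and $M\ge2$. Let $f$ be a real function such that $\hat f$ is $M$-Lipschitz and supported in $\B(0,M)$. If $\norm f_2$, $\norm f_\infty$ and $\norm{\hat f}_\infty$ are all at most $1$, then
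\[
\Ex\Big[\mathbf 1_{\lambda(\Gamma^\dagger)\ge1/M}\fint\abs{S_\Gamma f}^p\Big]\lesssim M^\eps.
\]
\end{theorem}

We may assume that $M$ is large in terms of $\eps$, and it suffices to obtain the bound $M^{C\eps}$. Put
\[
K=M^\eps,\qquad\eta=e^{-K},\qquad J=\lceil d(d+1)/(2\eps)\rceil.
\]
Thus $J=O(1)$, $K^{2J}\ge M^{d(d+1)}$, and $\eta$ is smaller than any fixed power of $1/M$. For $K^{-2J-1}\le\delta\le K^{2J+1}$ define the seminorm
\[
\Phi_\delta(g):=\delta^{-1/2}\Big(\Ex_\delta\Big[\mathbf 1_{\lambda(\Gamma^\dagger)\ge\eta}\fint\abs{S_\Gamma g}^p\Big]\Big)^{1/p}.
\]
We must show that $\Phi_1(f)\lesssim K^C$. For real $g$, orthogonality gives
\begin{equation}\label{eq:expand}
\fint\abs{S_\Gamma g}^p=\sideset{}{'}\sum_{\xi_1,\dots,\xi_{p-1}\in\Gamma^\dagger}F(\xi),\qquad F(\xi):=\hat g(\xi_1)\cdots\hat g(\xi_{p-1})\,\hat g(-\xi_1-\dots-\xi_{p-1}),
\end{equation}
where the prime means that all $p$ arguments of $\hat g$ are nonzero.

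We also need a localisation operator. Let $\hat\psi$ be an even smooth probability density supported in $\B(0,1)$. Let $0\le\hat\varrho\le1$ be even and smooth, equal to $1$ on $\B(0,1)$ and supported in $\B(0,2)$. For real $h\in\mathrm L^2$ set
\[
Th(x):=\psi(M^{-d-1}x)\,(\varrho_M*h)(x),\qquad\varrho_M(x)=M^d\varrho(Mx).
\]
Then $Th$ is real, and $\hat{Th}$ is smooth and supported in $\B(0,3M)$. For $1\le r\le\infty$ we have $\norm{Th}_r\lesssim\norm h_r$ and $\norm{\hat{Th}}_r\le\norm{\hat h}_r$. Also $\norm{\hat{Th}}_\infty\le\norm{Th}_1\lesssim M^C\norm h_2$.

\subsection{Bounds without cancellation}

Call a tuple of vectors in a lattice \emph{$\tau$-admissible} if its linear span contains no nonzero lattice vector of length less than $\tau$.

\begin{lemma}\label{lem:positive}
Let $0\le g\le1$ be supported in $\B(0,R)$, and let $1\le m\le d$. For all $\delta,\tau>0$,
\[
\Ex_\delta\sum_{\substack{\xi_1,\dots,\xi_m\in\Gamma^\dagger\\ \tau\text{-admissible}}}g(\xi_1)\cdots g(\xi_m)\lesssim\log(2+R/\tau)\,(1+\delta\norm g_1)^m.
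\]
\end{lemma}

\begin{proof}
Sort the tuples by their rank $j$. Rank $0$ contributes at most $1$, and rank $d$ contributes $O((\delta\norm g_1)^d)$ by \eqref{eq:siegelfull}.

Let $1\le j<d$. For each primitive sublattice $\Theta\subset\Z^m$ of rank $j$, fix a $j\times m$ matrix $C_\Theta$ whose rows are a basis of $\Theta$. Let $H(\Theta)$ be the largest absolute value of a $j\times j$ minor of $C_\Theta$. Every tuple of rank $j$ is uniquely of the form $yC_\Theta$, where $y=(y_1,\dots,y_j)$ is a linearly independent tuple in $\Gamma^\dagger$. Keep only the $j$ factors of $g$ belonging to the largest minor. By \eqref{eq:siegel} and a change of variables, $\Theta$ contributes $O(H(\Theta)^{-d}(\delta\norm g_1)^j)$.

For an admissible tuple, $\abs{y_1\wedge\dots\wedge y_j}\gtrsim\tau^j$ by Minkowski's theorem. So only those $\Theta$ with $H(\Theta)\lesssim(R/\tau)^j$ occur. By \cite{Sc68} there are $O(X^m)$ sublattices $\Theta$ with $H(\Theta)\le X$. Since $m\le d$, the sum of $H(\Theta)^{-d}$ is $O(\log(2+R/\tau))$.
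\end{proof}

\begin{lemma}\label{lem:trivial}
If $g$ is real and $\hat g$ is continuous and supported in $\B(0,3M)$, then
\begin{equation}\label{eq:dual}
\Phi_\delta(g)\lesssim K\big(\delta^{-1/2}\norm{\hat g}_\infty+\delta^{1/2}\norm{\hat g}_1\big).
\end{equation}
For real $h\in\mathrm L^2$,
\begin{equation}\label{eq:primal}
\Phi_\delta(Th)\lesssim K\big(\delta^{1/2}\norm h_\infty+\delta^{-1/2}\min\{\norm h_1,M^{d(d+1)}\norm h_\infty\}\big).
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:dual}, bound the last factor in \eqref{eq:expand} by $\norm{\hat g}_\infty$ and apply Lemma \ref{lem:positive} with $m=p-1$ and $\tau=\eta$.

For \eqref{eq:primal}, first let $G\ge0$ be supported in $\B(0,R)$, $R\ge1$. Unfolding one factor,
\[
\fint\Big(\sum_{\gamma\in\Gamma}G(\gamma+z)\Big)^p=\frac1{\covol(\Gamma)}\int_\E G(x)\Big(\sum_{\gamma\in\Gamma}G(x+\gamma)\Big)^{p-1}\de x.
\]
If $\lambda(\Gamma^\dagger)\ge\eta$, then $\lambda(\Gamma)\gtrsim\delta\eta^{d-1}$ by \eqref{eq:transfer}. We apply Lemma \ref{lem:positive} to $\Gamma$, which amounts to replacing $\delta$ by $1/\delta$. On the event $\lambda(\Gamma^\dagger)\ge\eta$, the $\mathrm L^p$ norm in $(\Gamma,z)$ of $\sum_\gamma G(\gamma+z)$ is therefore
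\[
\lesssim(K+\log R)\big(\norm G_\infty+\delta^{-1}\norm G_1\big).
\]
Take for $G$ the restrictions of $\abs{Th}$ to $\B(0,M^{d+1})$ and to the shells $\abs x\asymp2^iM^{d+1}$, $i\ge1$. On the $i$th shell the factor $\psi$ is $O(2^{-i(d+1)})$, so the bounds can be summed. Now \eqref{eq:primal} follows from \eqref{eq:poisson}.
\end{proof}

\subsection{Dependence on the covolume}

Let $Q(w)=\prod_{j=1}^d(w-j)^d$. Denote by $\mathcal P$ the kernel of the differential operator $Q(q+\partial_x)$. It consists of the functions $\sum_{j=1}^dP_j(x)e^{(j-q)x}$, where the $P_j$ are polynomials of degree less than $d$.

\begin{lemma}\label{lem:structure}
Let $h$ be real with $\norm h_2\le1$. For $\delta=e^x$ in the range above,
\[
\Phi_\delta(Th)^p=Y(x)+O(1),
\]
where $Y$ is smooth and $Q(q+\partial_x)Y=O(1)$.
\end{lemma}

\begin{proof}
Put $g=Th$ and sort the tuples in \eqref{eq:expand} by their rank $j$.

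\smallskip
\textbf{Rank less than $d$.} Replace the condition $\lambda(\Gamma^\dagger)\ge\eta$ by $\eta$-admissibility of the tuple. Group the tuples according to the sublattice $U$ in which their span meets $\Gamma^\dagger$. Each group contributes an amount depending only on $U$. After choosing measurably one basis for each discrete subgroup of rank $j$ in $\E$, we have a sum over primitive $j$-tuples of a function which does not depend on $\Gamma$ or $\delta$. By \eqref{eq:siegel} its expectation is a constant multiple of $\delta^j$. It therefore contributes an element of $\mathcal P$ to $\Phi_\delta(g)^p$.

The replacement only affects tuples for which $\Gamma^\dagger\setminus U$ contains a vector shorter than $\eta$. This cannot happen if $j=d-1$, because $\eta(3M)^{d-1}<\covol(\Gamma^\dagger)$. If $j\le d-2$, apply \eqref{eq:siegel} to a basis of $U$ together with the short vector. This bounds the error by $O(\delta\eta^d)$ times the expected sum of $\abs F$ over admissible tuples. By Lemma \ref{lem:positive}, the resulting error in $\Phi_\delta(g)^p$ is at most $\eta^d$ times a fixed power of $M$, which is $O(1)$.

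\smallskip
\textbf{Full rank.} This case occurs only when $d=p-1=2q-1$; put $n=q-1$. If $\Gamma^\dagger$ contains $d$ independent vectors in $\B(0,3M)$, then $\lambda(\Gamma^\dagger)\ge\eta$, by the same comparison with the covolume. The restriction indicated by the prime in \eqref{eq:expand} is also automatic. By \eqref{eq:siegelfull} and Mellin inversion, these tuples contribute
\[
Y_d(x)=c\int_{\operatorname{Re}w=d+1}\widetilde\phi(w)\zeta_d(w)Z(w)e^{(w-q)x}\de w,\qquad Z(w):=\int_{\E^d}F(\xi)\abs{\det\xi}^{w-d}\de\xi.
\]
The Mellin transform $\widetilde\phi$ is entire and decays rapidly on vertical strips.

Let $\F$ be the span of $\xi_1,\dots,\xi_q$, and put $\omega=\xi_1+\dots+\xi_q$. The determinant is the product of $\det_\F(\xi_1,\dots,\xi_q)$ and the determinant of the projections of the other $n$ vectors to $\F^\perp$. In the coordinates $(\F;\xi_1,\dots,\xi_q\in\F)$, Lebesgue measure has the Blaschke--Petkantschin Jacobian $c\abs{\det_\F}^{n}$. Hence
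\begin{equation}\label{eq:Z}
Z(w)=c\int\!\!\int_{\F^q}\hat g(\xi_1)\cdots\hat g(\xi_q)\,\abs{\det\nolimits_\F\xi}^{w-q}\,\CZ(\Psi_{\F,\omega},w-q)\de\xi\de\F,
\end{equation}
where $\Psi_{\F,\omega}$ is the function on $(\F^\perp)^n$ obtained by integrating
\[
\hat g(\xi_{q+1})\cdots\hat g(\xi_d)\,\hat g(-\omega-\xi_{q+1}-\dots-\xi_d)
\]
along $\F^n$. These functions form a bounded family in the Schwartz space, so \eqref{eq:Z} continues $Z$ meromorphically to $\operatorname{Re}w>q-1$. On the strip $q\le\operatorname{Re}w\le d+1$, the product $Q\zeta_dZ$ is holomorphic and of polynomial growth. Moving the contour,
\[
Q(q+\partial_x)Y_d(x)=c\int_{\operatorname{Re}w=q}\widetilde\phi(w)Q(w)\zeta_d(w)Z(w)e^{(w-q)x}\de w.
\]
Since $Q(q+i\tau)\zeta_d(q+i\tau)\gamma_n(i\tau)=O((1+\abs\tau)^C)$, it remains to prove that
\begin{equation}\label{eq:Zbound}
\abs{Z(q+i\tau)}\lesssim\abs{\gamma_n(i\tau)}\qquad\text{for real }\tau\ne0.
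\end{equation}

The inverse Fourier transform of $\Psi_{\F,\omega}$ at $(u_1,\dots,u_n)\in(\F^\perp)^n$ is
\[
\int_\E g(x_0)g(x_0+u_1)\cdots g(x_0+u_n)e^{2\pi ix_0\cdot\omega}\de x_0.
\]
Inserting the functional equation \eqref{eq:FE} in \eqref{eq:Z} therefore gives
\[
Z(q+i\tau)=c\,\gamma_n(i\tau)\int\!\!\int_\F W_1(\F,y)\,W_2(\F,y)\de y\de\F,
\]
where
\begin{align*}
W_1(\F,y)&=\int_{(y+\F^\perp)^q}g(x_0)\cdots g(x_n)\abs{\det\nolimits_{\F^\perp}(x_1-x_0,\dots,x_n-x_0)}^{-i\tau}\de x,\\
W_2(\F,y)&=\int_{\F^q}\hat g(\xi_1)\cdots\hat g(\xi_q)\abs{\det\nolimits_\F\xi}^{i\tau}e^{2\pi iy\cdot(\xi_1+\dots+\xi_q)}\de\xi.
\end{align*}
Clearly $\abs{W_1}\le(\CR\abs g)^q$. Choose a Schwartz function $g_1$ with $\hat g_1\ge\abs{\hat g}$ and $\norm{g_1}_2\lesssim1$. The Fourier transform of $W_2(\F,\cdot)$ is dominated by the $q$-fold convolution of $\hat g_1|_\F$, and this convolution is the Fourier transform of $(\CR g_1(\F,\cdot))^q$. By Plancherel's theorem and \eqref{eq:drury}, both $W_1$ and $W_2$ have norm $O(1)$ in $\mathrm L^2(\mathrm dy\de\F)$. Now \eqref{eq:Zbound} follows from the Cauchy--Schwarz inequality.
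\end{proof}

For integers $\abs k\le J$ let
\[
I_k=[2k\log K-1,\,2k\log K+1],\qquad N_k(h)=\sup_{x\in I_k}\Phi_{e^x}(Th).
\]
Each $N_k$ is a seminorm on real $\mathrm L^2$ functions, finite by \eqref{eq:dual}.

\begin{lemma}\label{lem:three}
There is $1\le L\lesssim\log K$ such that for all real $h$ with $\norm h_2\le1$ and all $\abs k<J$,
\[
N_k(h)\le L\big(N_{k-1}(h)+K^{-2/p}N_{k+1}(h)\big)+O(K^C).
\]
\end{lemma}

\begin{proof}
The three intervals lie in an interval of length $O(\log K)$. By Lemma \ref{lem:structure} and variation of constants, $\Phi_{e^x}(Th)^p$ agrees there with some $P\in\mathcal P$ up to an error $O(K^C)$. The space $\mathcal P$ is finite dimensional and translation invariant. So the coefficients of $P$, expanded at the centre of any $I_l$, are $O(\sup_{I_l}\abs P)$. We estimate the terms with $j\le q$ from $I_{k-1}$ and those with $j\ge q+1$ from $I_{k+1}$. This gives
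\[
\sup_{I_k}\abs P\lesssim(\log K)^d\Big(\sup_{I_{k-1}}\abs P+K^{-2}\sup_{I_{k+1}}\abs P\Big),
\]
and we take $p$th roots.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rosenthal}}

We remove the large values of $f$ as the covolume increases, and the large values of $\hat f$ as it decreases. Define real functions $f_k$ by
\[
f_k=f\,\mathbf 1_{\abs f\le K^{-k}}\quad(k\ge0),\qquad\hat f_k=\hat f\,\mathbf 1_{|\hat f|\le K^{k}}\quad(k\le0).
\]
Both definitions give $f_0=f$, and $\norm{f_k}_2\le1$.

For $k\ge0$, the difference $f_k-f_{k+1}$ is bounded by $K^{-k}$ and has $\mathrm L^1$ norm at most $K^{k+1}$. For $k\le0$, the Fourier transform of $f_k-f_{k-1}$ is bounded by $K^k$ and has $\mathrm L^1$ norm at most $K^{1-k}$. So Lemma \ref{lem:trivial} gives
\[
N_{k\pm1}(f_k-f_{k\pm1})\lesssim K^C\qquad(\abs k<J).
\]
Since $K^{2J}\ge M^{d(d+1)}$, the same lemma gives $N_J(f_J)\lesssim K$ and $N_{-J}(f_{-J})\lesssim K$. In the second bound we use $\norm{\hat f_{-J}}_1\lesssim M^dK^{-J}$.

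Put $b_k=(4L)^{-k}N_k(f_k)$. By Lemma \ref{lem:three}, for $\abs k<J$,
\[
b_k\le\tfrac14b_{k-1}+4L^2K^{-2/p}\,b_{k+1}+O\big((4L)^JK^C\big).
\]
For large $M$ we have $4L^2K^{-2/p}\le1/4$ and $(4L)^J\le K$. Considering the largest of the $b_k$, we conclude that $b_0\lesssim K^C$. In particular $\Phi_1(Tf)\lesssim K^C$.

Finally, the Lipschitz bound on $\hat f$ gives $|\hat f-\hat{Tf}|\le M^{-d}$. Hence $\Phi_1(f-Tf)\lesssim K$ by \eqref{eq:dual}, and $\Phi_1(f)\lesssim K^C$.\qed

\section{From averages to all translates}\label{sec:kakeya}

We now replace the average over $z$ by a supremum. Put $\beta=\frac{d}{2(d-1)}$.

\begin{prop}\label{prop:sup}
Let $0<\eps<1$, $M\ge2$, $1\le R\le M$ and $\sigma>0$. Let $(f_t)_{1\le t\le2}$ be real functions such that $\hat f_t(\xi)$ is continuous in $(t,\xi)$, is $\sigma M$-Lipschitz in $\xi$, and vanishes for $\abs\xi\ge R$. Suppose that
\[
\big\lVert\sup_t|\hat f_t|\big\rVert_2\le\sigma,\qquad\sup_t\norm{f_t}_\infty\le\sigma R^{-\beta}.
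\]
Then with probability $1-O(M^{-\eps})$,
\[
\Big(\int_1^2\sup_z\abs{S_\Gamma f_t(z)}^p\de t\Big)^{1/p}\le M^{4\eps}R^\beta\sigma.
\]
\end{prop}

\begin{proof}
We may take $\sigma=1$. Let $C_0$ be a large constant, and choose a prime $\ell$ between $(C_0RM^\eps)^{2\beta}$ and twice that number. Then $\ell\ge M^\eps$ and $\ell^{1/2}\lesssim M^\eps R^\beta$.

\smallskip
\textbf{Removing large Fourier coefficients.} Let $G=\sup_t|\hat f_t|$. The set $\{G>\ell^{1/2}\}$ has volume at most $1/\ell$. By \eqref{eq:hit}, with probability $1-O(M^{-\eps})$ it contains no nonzero vector of $\Gamma^\dagger$. In that case $S_\Gamma f_t=S_\Gamma h_t$ for all $t$, where
\[
\hat h_t:=\hat f_t\cdot\min\{1,\ell^{1/2}/|\hat f_t|\}.
\]
The function $h_t$ is real, $\hat h_t$ is $M$-Lipschitz, and
\begin{equation}\label{eq:h}
\norm{h_t}_2\le1,\qquad\norm{\hat h_t}_\infty\le\ell^{1/2},\qquad\norm{h_t}_\infty\le R^{-\beta}+\int_{G>\ell^{1/2}}G\lesssim M^\eps\ell^{-1/2}.
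\end{equation}

\smallskip
\textbf{Passing to a sublattice.} Let $\Gamma_0$ have law $\Pb$, and put $\Gamma_1=\ell^{1/d}\Gamma_0$. Choose a nonzero $a\in\ell^{-1}\Gamma_1/\Gamma_1\cong(\Z/\ell\Z)^d$ uniformly at random, and let $\Gamma=\Gamma_1+\Z a$. This lattice has the same covolume as $\Gamma_0$, and its law is $\SL(d,\R)$-invariant. So $\Gamma$ has law $\Pb$. Since $\Gamma^\dagger=\{\xi\in\Gamma_1^\dagger:\xi\cdot a\in\Z\}$,
\begin{equation}\label{eq:line}
S_\Gamma h_t(z)=\frac1\ell\sum_{j\bmod\ell}S_{\Gamma_1}h_t(z+ja).
\end{equation}

Let $\mathcal G$ be the event $\lambda(\Gamma_0^\dagger)\ge M^{-\eps}$, which has probability $1-O(M^{-\eps})$. On $\mathcal G$, by \eqref{eq:transfer} and the choice of $\ell$, every point of $\E$ is within $1/(4\pi R)$ of $\ell^{-1}\Gamma_1$. The frequencies of $S_\Gamma h_t$ lie in $\B(0,R)$, so Bernstein's inequality gives, for every $z_0\in\E$,
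\[
\sup_z\abs{S_\Gamma h_t(z)}\le2\max_{x\in\ell^{-1}\Gamma_1}\abs{S_\Gamma h_t(z_0+x)}.
\]
We insert \eqref{eq:line}, apply \eqref{eq:EOT} to $x\mapsto S_{\Gamma_1}h_t(z_0+x)$, and average over $z_0\in\E/\Gamma_1$. On $\mathcal G$ this yields
\begin{equation}\label{eq:kakeya}
\operatorname*{avg}_a\ \sup_z\abs{S_\Gamma h_t(z)}^p\lesssim\fint\abs{S_{\Gamma_1}h_t}^p.
\end{equation}

\smallskip
\textbf{Applying the moment inequality.} Put $g_t(x)=\ell^{1/2}h_t(\ell^{1/d}x)$, so that $S_{\Gamma_1}h_t(\ell^{1/d}z)=\ell^{1/2}S_{\Gamma_0}g_t(z)$. By \eqref{eq:h}, the norms $\norm{g_t}_2$, $\norm{g_t}_\infty$ and $\norm{\hat g_t}_\infty$ are $O(M^\eps)$. Moreover $\hat g_t$ is $M$-Lipschitz and supported in a ball of radius $O(M^3)$. So Theorem \ref{thm:rosenthal} and \eqref{eq:kakeya} give
\[
\Ex\big[\mathbf 1_{\mathcal G}\sup_z\abs{S_\Gamma h_t}^p\big]\lesssim(\ell^{1/2}M^{2\eps})^p\lesssim(M^{3\eps}R^\beta)^p.
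\]
We conclude by integrating in $t$ and using Markov's inequality.
\end{proof}

\section{Interlude II: band-limited approximation}\label{sec:approx}

We first decompose a single indicator function.

\begin{lemma}\label{lem:pieces}
Let $\Omega\subset\R^n$ be $s$-regular. There are real functions $f_j,b_j$, $j\ge0$, with Fourier transforms supported in $\B(0,2^j)$, such that
\[
\abs{f_j}+\Big\lvert\chi_\Omega-\sum_{i\le j}f_i\Big\rvert\lesssim b_j\lesssim1,\qquad\int(1+\abs x^2)\,b_j\lesssim2^{-js}.
\]
If $\Omega$ is curved and $s=1$, they can be chosen so that each $h$ among $f_j$, $b_j$, $2^{-j}x\cdot\nabla f_j$ and $2^{-j}x\cdot\nabla b_j$ satisfies
\begin{equation}\label{eq:curvedpieces}
\norm h_\infty\lesssim1,\qquad\int(1+\abs x)\abs h\lesssim1,\qquad|\hat h(\xi)|\lesssim2^{-j}(1+\abs\xi)^{-\frac{n-1}2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho$ be a real even Schwartz function with $\int\rho=1$ and $\hat\rho$ supported in $\B(0,1/2)$. Let $v=\rho^2*(1+\abs x)^{-n-3}$. Then $\hat v$ is supported in $\B(0,1)$, $v\asymp(1+\abs x)^{-n-3}$ and $\abs{\nabla v}\lesssim v$. Write $\rho_j(x)=2^{jn}\rho(2^jx)$, and define $v_j$ in the same way.

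Let $\mu_j$ be Lebesgue measure on the $2^{-j}$-neighbourhood of $\partial\Omega$. If $\Omega$ is curved, take $\mu_j=2^{-j}\sigma_\Omega$ instead. Define
\[
f_0=\rho*\chi_\Omega,\qquad f_j=(\rho_j-\rho_{j-1})*\chi_\Omega\quad(j\ge1),\qquad b_j=v_j*\mu_j.
\]
The measure $\mu_j$ has uniformly bounded support and total mass $O(2^{-js})$. It gives mass $O(2^{-jn})$ to every ball of radius $2^{-j}$, and mass $\asymp2^{-jn}$ if the centre is on $\partial\Omega$. Hence
\[
(1+2^j\dist(x,\partial\Omega))^{-n-3}\lesssim b_j(x)\lesssim(1+\abs x)^{-1},
\]
and the integral bound on $b_j$ holds. By the rapid decay of $\rho$, both $\abs{\chi_\Omega-\rho_j*\chi_\Omega}$ and $2^{-j}\abs{\nabla(\rho_j*\chi_\Omega)}$ are bounded by a constant times the left-hand side above. Together with $\abs{\nabla b_j}\lesssim2^jb_j$, this proves everything except the last bound in \eqref{eq:curvedpieces}.

By \eqref{eq:decay} and $|\hat\rho_j-\hat\rho_{j-1}|\lesssim2^{-j}\abs\xi$, that bound holds for $\hat f_j$, $\hat b_j$ and their gradients. The Fourier transform of $x\cdot\nabla h$ is $-n\hat h-\xi\cdot\nabla\hat h$, so it holds for the other two functions as well.
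\end{proof}

Now let $\Omega_1,\dots,\Omega_r$ be as in Theorem \ref{thm:general}, and put $\bs=(s_i)$ and $\bn=(n_i)$. For $\bj\in\Z_{\ge0}^r$, let $f_\bj$ and $b_\bj$ be the tensor products of the functions $f_{j_i}$ and $b_{j_i}$ attached to the $\Omega_i$. It is important to truncate the indices jointly, so that very high frequencies do not occur in two factors at once.

\begin{lemma}\label{lem:cross}
For every real $J\ge0$,
\[
\Big\lvert\chi_{\Omega_1\times\dots\times\Omega_r}-\sum_{\bs\cdot\bj\le J}f_\bj\Big\rvert\lesssim\sum_{J-1<\bs\cdot\bj\le J}b_\bj.
\]
\end{lemma}

\begin{proof}
We use induction on $r$. Let $J_1=\lfloor J/s_1\rfloor$, so that $J-1<s_1J_1\le J$. Replacing $\chi_{\Omega_1}$ by $\sum_{j\le J_1}f_j$ causes an error $O(b_{(J_1,0,\dots,0)})$, because $\chi_{\Omega_i}\lesssim b_0$. This settles the case $r=1$. If $r>1$, then in the $j$th term apply the inductive hypothesis to the other factors with $J-s_1j$ in place of $J$, and use $\abs{f_j}\lesssim b_j$.
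\end{proof}

\section{Uniform upper bounds: proof of Theorem \ref{thm:general}}\label{sec:upper}

We may assume that $V$ is large and $\eps$ is small. In case (b) we take $s_1=1$. Put
\[
k_0=\min\{k,d-1\},\qquad D=V^{\theta(k)},\qquad2^J=V/D,
\]
so that $V^{k-1}=D^{k+k_0}$. For a function $h$ on $\E$, let $h_t=h$ in case (a), and $h_t(x)=h(x_1/t,x_2,\dots,x_r)$ in case (b). Set
\[
X(h):=\sup_{1\le t\le2}\sup_z\abs{S_\Gamma(h_t\circ A^{-1})(z)}.
\]

\subsection{The volume term}

There are $O(\log^rV)$ indices $\bj$ with $\bs\cdot\bj\le J$. If also $\bs\cdot\bj>J-1$, then $V\int b_\bj\lesssim D$. By Lemma \ref{lem:cross} and \eqref{eq:poisson}, the discrepancy to be estimated is
\[
\lesssim D\log^rV+\sum_{\bs\cdot\bj\le J}\big(X(f_\bj)+X(b_\bj)\big).
\]
So it suffices to fix $\bj$ with $\bs\cdot\bj\le J$ and $h\in\{f_\bj,b_\bj\}$, and to show that
\begin{equation}\label{eq:goal}
X(h)\lesssim DV^{C\eps}\qquad\text{with probability }1-O(V^{-\eps}).
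\end{equation}

\subsection{Balancing the parameters}

Define
\[
P=V2^{-\bs\cdot\bj},\qquad\CN=V^{-1}2^{\bn\cdot\bj},\qquad P'=\begin{cases}P&\text{in case (a)},\\2^{2j_1/p}P&\text{in case (b)}.\end{cases}
\]
Here $P$ measures the variance of the sum, and $\CN$ the expected number of its terms. We have $P'\ge P\ge D\ge1$. In both cases the definition of $k$ gives $2^{\bn\cdot\bj}\le(V/P')^k$. Therefore
\begin{equation}\label{eq:balance}
\CN\le\frac{D^{k+k_0}}{(P')^k}\le\Big(\frac{D^2}{P'}\Big)^{k_0}.
\end{equation}
Let $R=r\max\{1,\CN^{1/d}\}$. Since $k_0\le d-1$,
\begin{equation}\label{eq:R}
R^{2\beta}\asymp\max\{1,\CN^{\frac1{d-1}}\}\le\max\{1,D^2/P'\}\le D\le P.
\end{equation}

\subsection{The remainder term}

The law of $X(h)$ depends on $A$ only through $V$. So we may assume that $A$ acts on $\R^{n_i}$ as multiplication by $2^{j_i}\CN^{-1/d}$. The Fourier transform of each $h_t\circ A^{-1}$ is then supported in $\{\abs{\xi_i}\le\CN^{1/d}\text{ for all }i\}$. This set has volume $O(\CN)$ and is contained in $\B(0,R)$.

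If $\CN\le V^{-\eps}$, then $X(h)=0$ with probability $1-O(V^{-\eps})$ by \eqref{eq:hit}. We may therefore assume that $\CN>V^{-\eps}$, and then $P'\le D^2V^\eps$ by \eqref{eq:balance}.

We claim that Proposition \ref{prop:sup} applies to the family $h_t\circ A^{-1}$, with $\sigma$ a large constant times $P^{1/2}$ and with $M=V^C$.
\begin{itemize}
\item The functions are $O(1)$, and $R^\beta\lesssim P^{1/2}$ by \eqref{eq:R}.
\item By Lemma \ref{lem:pieces}, the $i$th factor of $h$ has squared $\mathrm L^2$ norm $O(2^{-s_ij_i})$. In case (b), \eqref{eq:curvedpieces} gives the same bound for the supremum over $t$ of the Fourier transform of the first factor. Composing with $A^{-1}$ multiplies squared $\mathrm L^2$ norms by $V$, which gives $O(P)$.
\item The Fourier transforms have Lipschitz constant $O(V\norm A)$. Both this and $R$ are at most a fixed power of $V$.
\end{itemize}
In case (b), \eqref{eq:curvedpieces} shows that the proposition also applies with $2^{-j_1}x_1\cdot\nabla_{x_1}h$ in place of $h$. We have $\partial_th_t=-t^{-1}(x_1\cdot\nabla_{x_1}h)_t$, and every $\mathrm C^1$ function $G$ satisfies
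\[
\sup_{[1,2]}\abs G^p\lesssim2^{j_1}\int_1^2\big(\abs G^p+|2^{-j_1}G'|^p\big)\de t.
\]
Thus taking the supremum over $t$ costs a factor $2^{j_1/p}$. In both cases we obtain, with probability $1-O(V^{-\eps})$,
\[
X(h)\lesssim V^{C\eps}R^\beta(P')^{1/2}\lesssim V^{C\eps}\max\{P',D^2\}^{1/2}\lesssim DV^{C\eps},
\]
where the middle step uses \eqref{eq:R}. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:general}.\qed

\section{Lower bounds: proof of Theorem \ref{thm:lower}}\label{sec:lower}

As in \cite[Section 8]{KL}, we look for one large Fourier coefficient of the discrepancy, viewed as a function of $z\in\E/\Gamma$. For every nonzero $\xi\in\Gamma^\dagger$,
\begin{equation}\label{eq:coefficient}
\Delta^*(t)\ge\frac{t^{d_\dwn}}{\covol(\Gamma)}\abs{\hat\chi_{\Omega_\dwn}(t\xi_\dwn)}\abs{\hat\chi_{\Omega_\lef}(\xi_\lef)}.
\end{equation}
Fix $c_0>0$ such that both Fourier transforms are bounded away from zero on $\B(0,c_0)$.

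If $\Omega\subset\R^n$ is curved and $\rho$ is large, then by \eqref{eq:herz} the mean square of $\hat\chi_\Omega$ on $\{\rho\le\abs\xi\le2\rho\}$ is $\asymp\rho^{-n-1}$. Together with \eqref{eq:decay}, this shows that $\abs{\hat\chi_\Omega}\gtrsim\rho^{-(n+1)/2}$ on a subset $\Upsilon_\Omega(\rho)$ of this shell with volume $\gtrsim\rho^n$.

\smallskip
\textbf{Part (a).} For dyadic $T$ let $\rho=T^{d_\dwn/d_\lef+\eps}$. The set $\B(0,c_0/T)\times\Upsilon_{\Omega_\lef}(\rho)$ has volume $\gtrsim T^{\eps}$. By \eqref{eq:hit} and Borel--Cantelli, it almost surely meets $\Gamma^\dagger$ for all large $T$. For $T/2\le t\le T$, \eqref{eq:coefficient} then gives
\[
\Delta^*(t)\gtrsim T^{d_\dwn}\rho^{-\frac{d_\lef+1}2}\ge T^{\kappa_\lef-d\eps}.
\]

\smallskip
\textbf{Part (b).} The set $t^{-1}\Upsilon_{\Omega_\dwn}(t^{1+\eps})\times\B(0,c_0)$ has volume $\gtrsim t^\eps$, so it meets $\Gamma^\dagger$ with probability $1-O(t^{-\eps})$. When it does, $\Delta^*(t)\gtrsim t^{\kappa_\dwn-d\eps}$. As in the proof of Theorem \ref{thm:most}, the remaining values of $t$ almost surely form a thin set.

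\smallskip
\textbf{Part (c).} For a ball of radius $r_0$, the asymptotics of Bessel functions give
\[
\abs{\hat\chi_{\Omega_\lef}(\xi_\lef)}=c\abs{\xi_\lef}^{-\frac{d_\lef+1}2}\Big(\abs{\cos(2\pi r_0\abs{\xi_\lef}-\vartheta)}+O(\abs{\xi_\lef}^{-1})\Big),\qquad\vartheta=\frac{(d_\lef+1)\pi}4.
\]
As $d_\lef\not\equiv1\pmod 4$, the functions $\cos(x-\vartheta)$ and $\cos(2x-\vartheta)$ have no common zero. So there is an integer $m_0$ with the following property: for every $\xi_\lef$ with $\abs{\xi_\lef}\ge c_0$, some $1\le m\le m_0$ satisfies
\[
\abs{\hat\chi_{\Omega_\lef}(m\xi_\lef)}\gtrsim(1+\abs{\xi_\lef})^{-\frac{d_\lef+1}2}.
\]
For $\abs{\xi_\lef}<c_0$ the same bound holds with $m=1$. By Minkowski's theorem there is a nonzero $\xi\in\Gamma^\dagger$ with $\abs{\xi_\dwn}<c_0/(m_0t)$ and $\abs{\xi_\lef}\lesssim_\Gamma t^{d_\dwn/d_\lef}$. Applying \eqref{eq:coefficient} to $m\xi$ gives $\Delta^*(t)\gtrsim_\Gamma t^{\kappa_\lef}$.\qed

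\end{document}
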